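\documentclass[reqno]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{question}{Question}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}\newcommand{\DD}{\mathbb D}\newcommand{\FF}{\mathbb F}
\newcommand{\MM}{\mathbb M}\newcommand{\PP}{\mathbb P}\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Ec}{\mathcal E}\newcommand{\Fc}{\mathcal F}\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}\newcommand{\Oc}{\mathcal O}\newcommand{\Qc}{\mathcal Q}
\newcommand{\Sc}{\mathcal S}
\newcommand{\bp}{\mathbf p}\newcommand{\bn}{\mathbf n}\newcommand{\bF}{\mathbf F}
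\newcommand{\Aut}{\operatorname{Aut}}\newcommand{\ord}{\operatorname{ord}}
\newcommand{\GL}{\operatorname{GL}}\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Frac}{\operatorname{Frac}}\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\red}[1]{\widetilde{#1}}
\newcommand{\ps}[2]{#1[\![#2]\!]}\newcommand{\ls}[2]{#1(\!(#2)\!)}

\begin{document}

\title[Symmetries of the $p$-adic disc]{Formal Groups, Period Maps and Symmetries of the $p$-adic Open Unit Disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Phi$ be an \'etale map from the open unit disc over a $p$-adic field to the projective line. Suppose that $\Phi$ turns one automorphism of the disc, whose reduction has infinite order, into a M\"obius transformation. We prove that $\Phi$ is the logarithm of a formal group or comes from the Gross--Hopkins period map of a Lubin--Tate deformation space of height two. We then classify, near the boundary, the $p$-adic Lie groups that act on the disc with infinite reduction and no finite orbit. Over an unramified base the non-solvable ones are conjugate to subgroups of Morava stabilizer groups. We also characterize both kinds of automorphisms by their periodic multipliers.
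\end{abstract}

\maketitle

\section*{Introduction}

This paper is about groups of power series acting on the $p$-adic open unit disc $\DD$, and about which of them come from formal groups. Let $K$ be a finite extension of $\QQ_p$ with residue field $\Bbbk$. The series $u\in\ps{\Oc_K}{x}$ with $|u(0)|<1$ and $|u'(0)|=1$ form a profinite group $\Aut(\DD)$ under composition. The reduction $\red u$ of such a series is an automorphism of $\ls{\Bbbk}{x}$.

Lubin \cite{Lub} suggested that a formal group is responsible whenever a nontorsion invertible series commutes with a noninvertible one. However, formal groups produce invertible series in two different ways.

First, a formal group $\Gc$ over $\Oc_K$ gives the maps $x\mapsto a(x)+_\Gc b$ with $a\in\Aut(\Gc)$. The logarithm of $\Gc$ turns them into affine maps of the line.

Second, let $F$ be a finite extension of $\QQ_p$ and $D$ the quaternion division algebra over $F$. The deformation space of a formal $\Oc_F$-module of height two is a disc, and each $d$ in the Morava stabilizer group $\Oc_D^\times$ acts on it by an automorphism $\gamma_d$. The period map $\Phi_F:\DD\to\PP^1$ of Gross and Hopkins \cite{GH} turns the $\gamma_d$ into M\"obius transformations. Their dynamics is studied in \cite{GK}. They form a non-solvable group, and lie outside the setting of Lubin's conjecture.

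Are there any other examples? For an \'etale analytic map $\Phi:\DD\to\PP^1$ defined over $K$, put
\[
\Aut(\Phi)=\{\gamma\in\Aut(\DD): \Phi\circ\gamma=\theta(\gamma)\circ\Phi\ \text{ for some }\theta(\gamma)\in\PGL_2(K)\}.
\]
Write $\breve K$ for the completed maximal unramified extension of $K$. Our main result says that a single symmetry forces $\Phi$ to be of one of the two kinds.

\begin{TheoremA}
Suppose that $\Aut(\Phi)$ contains an element whose reduction has infinite order. Then one of the following holds.
\begin{enumerate}
\item[(i)] After composition with an element of $\PGL_2(K)$, the map $\Phi$ is the logarithm of a formal group of finite height over $\Oc_K$.
\item[(ii)] There is a finite extension $F/\QQ_p$ with the following property. Over a finite extension of $\breve K$, and after composition with a M\"obius transformation,
\[
\Phi=\Phi_F\circ z,
\]
where $z$ is a finite \'etale map from an annulus $r<|x|<1$ onto an annulus $r'<|x|<1$. Moreover $\theta$ takes values in $D^\times/F^\times$, and each $\gamma$ in an open subgroup of $\Aut(\Phi)$ satisfies $z\circ\gamma=\gamma_d\circ z$ for some $d\in\Oc_D^\times$.
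\end{enumerate}
If $K/\QQ_p$ is unramified, then in case \textup{(ii)} so is $F$, and $z$ can be chosen to be an automorphism of the whole disc over $\breve K$ which conjugates $\Aut(\Phi)$ into $\Oc_D^\times/\Oc_F^\times$.
\end{TheoremA}

For ramified $K$ the annulus cannot in general be replaced by the disc (Example~\ref{ex}). No Frobenius structure is assumed in Theorem~A, and constructing one is the main part of the proof. The next two theorems are consequences whose hypotheses do not mention $\Phi$.

\begin{TheoremB}
Let $G\subset\Aut(\DD)$ be a closed subgroup which is a $p$-adic Lie group and has infinite reduction.
\begin{enumerate}
\item If the Lie algebra of $G$ is not solvable, then $G\subset\Aut(\Phi)$ for some $\Phi$ as in Theorem~\textup{A(ii)}. In particular, if $K$ is unramified, then $G$ is conjugate over $\breve K$ to a subgroup of $\Oc_D^\times/\Oc_F^\times$ acting on Lubin--Tate space.
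\item If the Lie algebra is solvable and $G$ has no finite orbit in $\DD(\CC_p)$, then $G$ consists of maps $x\mapsto a(x)+_\Gc b$ for a formal group $\Gc$ of finite height over $\Oc_K$.
\end{enumerate}
\end{TheoremB}

\begin{TheoremC}
Let $u\in\Aut(\DD)$ fix $0$. Assume that $\lambda=u'(0)$ is not a root of unity and that $\red u$ has infinite order. Suppose that, for every $n$, each point of period $n$ in $\DD(\CC_p)$ has multiplier $\lambda^{n}$ or $\lambda^{-n}$ times a root of unity. If the exponent is always positive, then $u$ is an automorphism of a formal group over $\Oc_K$. Otherwise $u\in\Aut(\Phi)$ for some $\Phi$ as in Theorem~\textup{A(ii)}.
\end{TheoremC}

Theorem~C is a local $p$-adic counterpart of the characterization of exceptional rational maps by their multipliers \cite{JX}.

Earlier work concerns the first construction. Laubie, Movahhedi and Salinier \cite{LMS}, Sarkis \cite{Sar}, and Hsia and Li \cite{HL} recover the formal group by applying the field of norms to the reduction of an abelian Lie group of series. Specter \cite{Spe}, Berger \cite{Be17} and Poyeton \cite{Poy} use $p$-adic Hodge theory. For series whose iterates have simple roots, Berger \cite{Be19} proves Lubin's conjecture over $\ZZ_p$, and also for $e(K/\QQ_p)\le p-1$ when the commutant is large. Debaisieux \cite{Deb} treats height one over every $K$. The simple root form of the conjecture, which includes the conjecture that closes \cite{HL}, is a by-product of the easier half of Theorem~A (Corollary~\ref{cor:lubin}). We know of no earlier converse for the second construction.

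Several of our tools are borrowed. Lemmas~\ref{lem:system} and~\ref{lem:frame} are rank two cases of results of Dwork and Robba \cite{DR,Ro}. Expanding a group law in one of its variables, as in \S\ref{ss:formal}, is a device of Li \cite{Li} and Berger \cite{Be19}. Propositions~\ref{prop:ff} and~\ref{prop:unique} are modelled on de Jong's full faithfulness theorem \cite{dJ98} and Tsuzuki's minimal slope theorem \cite{Ts}. Those theorems require a Frobenius structure, so we need different proofs. The second proof uses the contracting property of the operator $\psi$, familiar from $(\varphi,\Gamma)$-modules \cite{Co}.

Section~\ref{s:prelim} attaches a differential system to $\Phi$ and describes it at the generic point of the boundary. In Section~\ref{s:formal} the symmetry is used to construct a formal group at that point, which proves Theorem~A when the system is reducible. Section~\ref{s:irred} treats the irreducible case. Section~\ref{s:app} contains the applications and some final remarks.

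\section{Preliminaries}\label{s:prelim}

\subsection{Rings of power series}
In this section $K$ may also be a finite extension of $\breve\QQ_p$. We fix a uniformizer $\pi$, normalize $|p|=1/p$, and use the following notation.
\begin{itemize}
\item $R=\ps{\Oc_K}{x}$ and $\Ec^+=R[1/p]$. The latter is a principal ideal domain.
\item $\Hc$ is the ring of analytic functions on $\DD$ over $K$. The sup norms $|\cdot|_r$ on the discs $|x|\le r<1$ extend multiplicatively to $\Frac\Hc$.
\item $\Ec$ is the completion of $\Frac R$ for the Gauss norm $|f|=\lim_{r\to1}|f|_r$. It is discretely valued, with residue field $\ls{\Bbbk}{x}$.
\item $\ord f$, for $f\in\pi^n\Oc_\Ec^\times$, is the $x$-adic order of the reduction of $\pi^{-n}f$.
\item $\Sc$ is the ring of series $s=\sum s_ky^k$ over $\Ec$ that converge for $|y|<1$. We put $|s|_\rho=\max|s_k|\rho^k$ and $|s|=\sup|s_k|$.
\item $\Sc^b$ is the subring of bounded series. We write $s\approx t$ if $s-t\in\Sc^b$, and $[s]$ for the class of $s$ in $\Sc/\Sc^b$.
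\item $\partial=d/dx$ and $\partial^{[k]}=\partial^k/k!$. On $\Sc$ we put $\partial_1=\partial-\partial_y$.
\end{itemize}
The norm of a matrix is the largest norm of an entry.

A nonzero $f\in\Hc$ lies in $\Ec^+$ exactly when it has finitely many zeros. Their number is then $\ord f$, and $|f|_r\ge|f|\,r^{\ord f}$. In particular $\Hc^\times=(\Ec^+)^\times$. We write $f(x+y)=\sum(\partial^{[k]}f)y^k$, which lies in $\Sc^b$ if $f\in\Ec$. For nonzero $f\in\Frac\Hc$ we have
\begin{equation}\label{eq:logder}
f(x+y)/f(x)=1+\textstyle\sum_{k\ge1}c_ky^k\quad\text{with}\quad|c_k|_r\le r^{-k}.
\end{equation}
This is clear for $f\in\Hc$, and series with this property form a group.

The subgroups $\pi^n\Oc_\Ec+x^nR$ define the \emph{weak topology} on each $\pi^{-j}\Oc_\Ec$. Ring operations, inversion of units and the $\partial^{[k]}$ are weakly continuous. If $\Bbbk$ is finite, then $R$ is compact, and a subset of $\Oc_\Ec$ is relatively compact as soon as its poles are bounded modulo each power of $\pi$.

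\begin{lemma}\label{lem:lattice}
Let $N$ be a finite free $\Ec^+$-module and $\Lambda$ an $\Oc_\Ec$-lattice in $N\otimes\Ec$. Then $N\cap\Lambda$ is a free $R$-module, and its bases are bases of $N$ and of $\Lambda$.
\end{lemma}

\begin{proof}
The module $N\cap\Lambda$ lies between $p^nN_0$ and $p^{-n}N_0$ for some $n$, where $N_0$ is the $R$-span of a basis of $N$. Its quotient by $\pi$ embeds in $\Lambda/\pi\Lambda$, so is free over $\ps{\Bbbk}{x}$. Hence $N\cap\Lambda$ is free, and it spans $\Lambda/\pi\Lambda$ by comparison of ranks.
\end{proof}

\subsection{Differential systems of rank two}\label{ss:systems}
For row vectors put $\la m,n\ra=m_1n_2-m_2n_1$ and $w(m)=\la m,m'\ra$.

\begin{definition}
A \emph{system} is a $\partial$-stable $\Ec^+$-submodule $M\subset\Hc^2$ spanned by the rows of a matrix $Y\in\GL_2(\Hc)$. Two systems are \emph{isomorphic} if $M_1=M_2A$ for some $A\in\GL_2(K)$.
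\end{definition}

We can always arrange that $\det Y=1$ and $Y(0)=1$.

\begin{lemma}\label{lem:system}
Let $m\in\Hc^2$ be such that $w=w(m)$ is nonzero and bounded. Then
\[
\kappa_m=\la m(x),m(x+y)\ra=\textstyle\sum\kappa_ky^k
\]
has coefficients in $\Ec^+$ with $|\kappa_k|\le k|w|$, and $M(m)=\sum_i\Ec^+\partial^im$ is a system.
\end{lemma}

\begin{proof}
With $\Phi=m_2/m_1$ we have
\[
\kappa_m=w(x)\,\frac{m_1(x+y)}{m_1(x)}\int_0^y\frac{\Phi'(x+t)}{\Phi'(x)}\,dt .
\]
So $|\kappa_k|_r\le kr^{-k}|w|_r$ by \eqref{eq:logder}. By induction on $i$, all $\la\partial^im,\partial^jm\ra$ lie in $\Ec^+$. Hence $M(m)$ is free of rank two, and $\la M(m),M(m)\ra$ is a nonzero $\partial$-stable ideal of $\Ec^+$. It is therefore the unit ideal.
\end{proof}

By Lazard's theorem \cite{La}, an \'etale map $\Phi$ can be written as $m_2/m_1$ with $m\in\Hc^2$ nowhere zero. Then $w(m)$ is a unit, and we call $M(m)$ the system of $\Phi$.

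Conversely, every system $M$ contains a vector $m$ with $w(m)\ne0$, and then $M=M(m)$. Put $M_\Ec=M\otimes\Ec$. By Lemma~\ref{lem:system}, the Taylor series $n(y)=\sum(\partial^{[k]}n)y^k$ of any $n\in M_\Ec$ has coefficients of size $O(k)$. The same holds for
\[
T(y)=Y(x+y)Y(x)^{-1}\in\GL_2(\ps{\Ec^+}{y}).
\]
We call $M$ \emph{bounded} if $Y$ is. Setting $x=0$ shows that this is equivalent to the boundedness of $T$, and so to that of $\kappa_m$.

For $\phi\in R$ with $|\phi(0)|<1$, the rows of $Y\circ\phi$ span a system $\phi^*M$. It \emph{depends only on $\red\phi$}, because $T$ converges when $y$ is replaced by an element of $\pi R$.

We call $M$ \emph{reducible} if it contains a nonzero constant vector $v$. Equivalently, $\la v,m\ra$ is bounded for some such $v$. If $M$ is unbounded, then $v$ is unique up to a scalar. A system with a $\partial$-stable submodule of rank one is reducible: the saturation is generated by a nowhere vanishing $n$ with $w(n)=0$, which is a unit times a constant vector.

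An irreducible system stays irreducible over extensions of $K$. Indeed, if $m_1$ is unbounded and $m_2-cm_1$ is bounded, then $c$ is a limit of quotients of coefficients. It follows that, for irreducible $M$,
\begin{equation}\label{eq:schur}
MA=M\ \Longrightarrow\ A\text{ is scalar}.
\end{equation}
Otherwise $M(A-c)$ would have rank one for an eigenvalue $c$ of $A$.

\subsection{The generic point}

\begin{lemma}\label{lem:frame}
Let $M$ be unbounded. The vectors $n\in M_\Ec$ such that $\la n,v(y)\ra$ is bounded for all $v\in M_\Ec$ form a line $U$. If $\bn\in U$ and $\la\bp,\bn\ra=1$, then
\[
\bp(y)=e\cdot(\bp+L\bn),\qquad\bn(y)=e^{-1}\bn,
\]
where $e\in1+y\ps{\Oc_\Ec}{y}$ and $L\in y\Sc$ is unbounded.
\end{lemma}

\begin{proof}
Write $M=M(m)$, $w=w(m)$ and $m(y)=a\,m+b\,m'$. Then $b=\kappa_m/w$ is unbounded. Taking first coordinates and using \eqref{eq:logder} gives $|a_k+(m_1'/m_1)b_k|_r\le r^{-k}$. Eliminate $m_1'/m_1$ and let $r\to1$. We find that $|a_k|\le1$ if $b_k=0$, and that the closed balls in $\Ec$ with centres $-a_k/b_k$ and radii $1/|b_k|$ meet pairwise. They have a common point $\beta$, so $e=a+\beta b$ lies in $1+y\ps{\Oc_\Ec}{y}$.

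With $\bn=(m'-\beta m)/w$ and $L=\kappa_m/e$ we get $m(y)=e(m+L\bn)$. Since $m'(y)=\partial_ym(y)$, it follows that $U=\Ec\bn$. The definition shows that $U$ is $\partial$-stable, and $\la m(y),\bn(y)\ra=1$ then gives $\bn(y)=e^{-1}\bn$. This settles the case $\bp=m$. Replacing $\bp$ by $f\cdot(\bp+c\bn)$ replaces $e$ and $L$ by
\begin{equation}\label{eq:change}
e\,\frac{f(x+y)}{f(x)}\qquad\text{and}\qquad f(x)^2\bigl(L+c(x+y)e^{-2}-c(x)\bigr),
\end{equation}
which gives the general case.
\end{proof}

We call $(\bp,\bn)$ a \emph{frame}. Write $e_1\sim e_2$ if $e_1/e_2=f(x+y)/f(x)$ for some $f\in\Ec^\times$. By \eqref{eq:change}, the class of $e$ and the line $\Ec[L]$ depend only on $M$.

Let $\beta$ be the coefficient of $y$ in $e$, and let $w=w(\bp)$. Then $\bp'=\beta\bp+w\bn$ and $\bn'=-\beta\bn$. Differentiating the formulas of the lemma gives
\begin{gather}
\partial_ye=\beta(x+y)e,\quad\partial_yL=w(x+y)e^{-2},\quad\partial_1e=-\beta e,\quad\partial_1L=2\beta L-w,\label{eq:diff}\\
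\la\bp',\bp''\ra=\beta w'-(\beta'+\beta^2)w.\label{eq:riccati}
\end{gather}

\subsection{Quasi-logarithms}\label{ss:quasi}
Let $\Fc$ be a one-dimensional formal group over $\Oc_\Ec$ of finite height $h$. Write $[p](y)\equiv\eta y^{p^h}+\cdots\pmod\pi$ with $\eta\in\Oc_\Ec^\times$. A \emph{quasi-logarithm} of $\Fc$ is a series $s\in\Sc$ such that $\partial_ys$ and $s(\Fc(y_1,y_2))-s(y_1)-s(y_2)$ are bounded. By Dieudonn\'e theory, the classes of quasi-logarithms form an $\Ec$-subspace $\Qc\subset\Sc/\Sc^b$ of dimension $h$ \cite[\S5.3]{Ka}.

\begin{lemma}\label{lem:growth}
Let $s$ be an unbounded quasi-logarithm. There are radii $\rho_n=\rho_0^{1/p^{hn}}\in|\CC_p^\times|$ and integers $k_n=k_0p^{hn}$ such that $s_{k_n}y^{k_n}$ is the unique largest term of $s$ at radius $\rho_n$, and
\[
|s|_{\rho_n}=p^n|s|_{\rho_0},\qquad\ord s_{k_{n+1}}=\ord s_{k_n}+k_n\ord\eta .
\]
\end{lemma}

\begin{proof}
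The series $s\circ[p]-ps$ is bounded. Choose $\rho_0$ so that $|s|_{\rho_0}$ exceeds its norm, $s$ has a unique largest term at $\rho_0$, and $\eta y^{p^h}$ dominates $[p]$ at all radii $\ge\rho_0$. Then at radius $\rho_{n+1}$ we have $ps=s_{k_n}\eta^{k_n}y^{k_{n+1}}$ up to smaller terms, by induction on $n$.
\end{proof}

Hence $|s_k|=O(k^{1/h})$, and $\|s\|=\limsup_{\rho\to1}|s|_\rho|\log\rho|^{1/h}$ is a norm on $\Qc$.

Let $Q\ge1$ be a power of $p$. A \emph{twist of degree $Q$} is a map $\tau$ on $\Hc$, $\Ec$ and $\Sc$ given by $x\mapsto x^Q$, by $y\mapsto(x+y)^Q-x^Q$, and by a continuous automorphism of $K$ that lifts the $Q$-th power map of $\Bbbk$. For $s\in\Sc$ and $\rho$ near $1$ we have $|\tau s|_\rho=|s|_{\rho^Q}$. Therefore
\begin{equation}\label{eq:slope}
|\tau s|=|s|,\qquad\|\tau s\|=Q^{-1/h}\|s\|.
\end{equation}
Twists preserve $\Qc$. Indeed, $(x+y)^Q-x^Q$ reduces to a Frobenius homomorphism of $\red\Fc$, and by Taylor's formula $s(t_1)-s(t_2)$ is bounded whenever $\partial_ys$ is bounded and $t_1\equiv t_2\pmod\pi$.

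We say that an unbounded system $M$ has \emph{type $\Fc$} if $[L]\in\Qc$. The system $\tau^*M$ spanned by $\tau(M)$ then has type $\Fc$ too, with invariants $\tau e$ and $\tau L$.

\begin{lemma}\label{lem:count}
Among any $h+1$ systems of type $\Fc$, there are two with $e_i^2\sim e_j^2$.
\end{lemma}

\begin{proof}
Take a shortest relation $[L_1]+c_2[L_2]+\cdots=0$ and apply $\partial_1-2\beta_1$. By \eqref{eq:diff} and minimality, $2\beta_1-2\beta_2=c_2'/c_2$. This means that $e_1^2\sim e_2^2$.
\end{proof}

\subsection{Lubin--Tate space}\label{ss:LT}
Let $F/\QQ_p$ be finite, with uniformizer $\varpi$ and residue field $\FF_q$. Let $\sigma$ be the Frobenius of $\breve F/F$. The formal $\Oc_F$-module over $\FF_q$ with $[\varpi](X)=X^{q^2}$ has universal deformation ring $\ps{\Oc_F}{x}$. Over $\overline\FF_p$ it is the only formal $\Oc_F$-module of dimension one and height two.

The Dieudonn\'e isocrystal of the universal deformation has a rank two summand on which $F$ acts by scalars. Coordinates in a horizontal basis identify this summand with an irreducible system $M_F$ over $F$. Let $m_F$ generate its Hodge line. The period map $\Phi_F$ is the ratio of the coordinates of $m_F$.

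Suppose that $K\supset F$ and that $z\in\Oc_\Ec^\times$ has $\ord z>0$. Write $z=z_0+t$ with $z_0\in xR$ and $|t|<1$. For $n\in M_F$ put $n\circ z=\sum(\partial^{[k]}n\circ z_0)t^k$. This element of $(z_0^*M_F)_\Ec$ depends only on $z$, and the notation extends semilinearly to $(M_F)_\Ec$.

We use the following standard facts; see \cite[\S\S22--25]{GH}, \cite[Ch.~5]{RZ} and, for the canonical subgroup, \cite{Lu79}.
\begin{enumerate}
\item[(LT1)] $\Phi_F$ is \'etale, and injective on $|x|\le|\varpi|$. We normalize so that $|w(m_F)|=1$, and write $(m_F,\bn_F)$ for the associated frame.
\item[(LT2)] Frobenius is the map $n\mapsto n(x^q)\Pi^{-1}$ for some $\Pi\in\GL_2(F)$, so that $(x^q)^*M_F=M_F\Pi$. We have $D^\times=\{d\in\GL_2(\breve F):\Pi\sigma(d)=d\Pi\}$. For $d\in\Oc_D^\times$, the automorphism $\gamma_d$ is defined over the unramified quadratic extension of $F$ and depends continuously on $d$, and $m_F\circ\gamma_d$ is proportional to $m_Fd$.
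\item[(LT3)] The quotient by the canonical subgroup gives $\phi_F\in x^q+\varpi\Oc_\Ec$ with
\[
(m_F\circ\phi_F)\Pi^{-1}=\delta_Fm_F,\qquad(\bn_F\circ\phi_F)\Pi^{-1}=\alpha_F\bn_F .
\]
Here $|\delta_F|=|\varpi|$, and $\alpha_F\in\Oc_\Ec^\times$ lifts the Hasse invariant, so $\ord\alpha_F>0$.
\end{enumerate}
If $\red\gamma_d=x$, then $M_Fd=M_F$, and $d$ is central by \eqref{eq:schur}. So $\Phi_F$ does satisfy the hypothesis of Theorem~A.

\section{The formal group at the boundary}\label{s:formal}

In this section and the next, $K$ is finite over $\QQ_p$ and $\Phi=m_2/m_1$ is \'etale, with system $M=M(m)$. We fix $u\in\Aut(\Phi)$ whose reduction has infinite order.

\subsection{Construction}\label{ss:formal}
High iterates of $u$ are close to the identity on small discs, but they still move points near the boundary a long way. Seen from such points, they converge to the translations of a formal group.

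\begin{proposition}\label{prop:formal}
The system $M$ is unbounded. For the frame with $\bp=m$, the series $\Fc(t,y)=L^{-1}(L(t)+L(y))$ is a formal group of finite height over $\Oc_\Ec$.
\end{proposition}

\begin{proof}
Let $Y$ have rows $m,m'$, and put $(a,b)=m(x+y)Y(x)^{-1}$. The iterates $u_j=u^{\circ j!}$ tend to $x$. So $J_j\cdot(m\circ u_j)=mg_j$, where $g_j\to1$ in $\GL_2(K)$, $J_j\in\Hc^\times$ and $J_j(0)\to1$. For large $j$ we have $J_j\in R^\times$, and differentiation gives $Yg_j=C_j\cdot(Y\circ u_j)$ with $C_j\in\GL_2(R)$.

Fix $t\in\CC_p$ with $0<|t|<1$. Since $\red u_j\ne x$, Weierstrass preparation gives $x_j\in\DD(\CC_p)$ with $u_j(x_j)=x_j+t$. Since $u_j\to x$, we have $|x_j|\to1$. The matrices
\[
Z_j=Y(x_j)g_jY(x_j)^{-1}=C_j(x_j)\,Y(x_j+t)Y(x_j)^{-1}
\]
are bounded, by the estimate for $T$.

Choose a nonprincipal ultrafilter on the integers $j$. Let $\Omega$ be the ring of bounded sequences in $\CC_p$, modulo those tending to $0$ along it. This is a complete algebraically closed field \cite[III.2]{Rob}. The map $f\mapsto(f(x_j))_j$ is isometric on $R$, so it extends to an embedding $\Ec\subset\Omega$. The series $u_j(x_j+y)-x_j$ define $\delta\in\ps{\Oc_\Omega}{y}$ with $\delta(0)=t$. The $Z_j$ define a matrix $Z$ over $\Omega$ of trace $2$ and determinant $1$. The relation between $m\circ u_j$ and $mg_j$ becomes
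\begin{equation}\label{eq:limit}
(a,b)(\delta(y))\ \text{ is proportional to }\ (a,b)(y)\,Z\qquad(y\in\Omega,\ |y|<1).
\end{equation}

If $M$ were bounded, then $Z=1$, and \eqref{eq:limit} at $y=0$ would give $b(t)=0$. But a nonzero bounded series over $\Ec$ has no zeros of absolute value close to $1$. So $M$ is unbounded.

Now $L$ is a M\"obius function of $b/a$. Hence $L\circ\delta=\mu\circ L$ for a unipotent M\"obius map $\mu$. Being unbounded, $L$ takes every value in $\Omega$, while $L\circ\delta$ has no poles. So $\mu$ fixes $\infty$ and is a translation:
\begin{equation}\label{eq:transl}
L(\delta(y))=L(t)+L(y).
\end{equation}

Write $\Fc(X,y)=X+\sum_{n\ge1}\Fc_n(X)y^n$. By \eqref{eq:diff}, $\partial_yL$ is a unit of $\Sc^b$. Expanding $L(\Fc)=L(X)+L(y)$ in powers of $y$ expresses $\Fc_n$ as a polynomial over $\Ec$ in $1/\partial_yL$ and the derivatives of $L$ of positive order. So $\Fc_n$ is bounded. The same recursion applied to \eqref{eq:transl} shows that $\Fc_n(t)$ is the $n$-th coefficient of $\delta$, so $|\Fc_n(t)|\le1$. For $|t|$ near $1$ we have $|\Fc_n(t)|=|\Fc_n|\,|t|^{N}$, with $N$ depending only on $\Fc_n$. Letting $|t|\to1$ gives $|\Fc_n|\le1$.

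Finally, if $[p]\equiv0\pmod\pi$, then $pL=L\circ[p]$ would be bounded. So the height is finite.
\end{proof}

Thus $M$ has type $\Fc$. We keep the notation $h$ and $\eta$ of \S\ref{ss:quasi}. The largest terms of $L$ agree, up to smaller ones, with those of $\kappa_m=eL$, whose coefficients lie in $\Ec^+$. So Lemma~\ref{lem:growth} gives
\begin{equation}\label{eq:eta}
\ord\eta\ge0 .
\end{equation}

\subsection{The reducible case}

\begin{proposition}\label{prop:red}
Suppose that $m_1$ is bounded. Then $\Phi$ has no poles, and $(\Phi-\Phi(0))/\Phi'(0)$ is the logarithm of a formal group of finite height over $\Oc_K$. In particular, case \textup{(i)} of Theorem~\textup{A} holds whenever $M$ is reducible.
\end{proposition}

\begin{proof}
The constant vectors of $M$ are the multiples of $(0,1)$. So $e=m_1(x+y)/m_1(x)$ and $L=m_1(x)^2(\Phi(x+y)-\Phi(x))$. The system $u^*M$ has the same constant vectors, so $\Phi\circ u=c_1\Phi+c_0$ for some constants $c_0,c_1$.

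It follows that $u(x+y)-u(x)$ is an isomorphism from $\Fc$ to the formal group obtained by substituting $u$ in its coefficients. Hence $(\eta\circ u)\,u'^{\,p^h-1}\equiv\eta\pmod\pi$. Also $(\Phi'\circ u)\,u'=c_1\Phi'$. So $\eta/\Phi'^{\,p^h-1}$, scaled to be a unit, reduces to an eigenvector of $\red u$. A power of this eigenvector is fixed by $\red u$. It is constant, since $\ls{\Bbbk}{x}$ is finite over any closed subfield strictly containing $\Bbbk$. Therefore
\[
\ord\eta=(p^h-1)\ord\Phi'=-2(p^h-1)\ord m_1 .
\]
By \eqref{eq:eta}, $m_1$ has no zeros, so $\Phi'\in(\Ec^+)^\times$. The coefficients of $\Fc$ thus lie in $\Ec^+\cap\Oc_\Ec=R$. Setting $x=0$ gives the required formal group. Its height is finite because $\Phi$ is unbounded.
\end{proof}

\section{The irreducible case}\label{s:irred}

We shall show that an irreducible system of type $\Fc$ is determined by the class of $e^2$. By Lemma~\ref{lem:count}, $M$ then has only finitely many twists, and this provides a Frobenius structure.

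\subsection{From the boundary to the disc}

\begin{proposition}\label{prop:ff}
Let $M_1,M_2$ be systems of type $\Fc$ with $\Ec[L_1]=\Ec[L_2]$. Then $M_1$ and $M_2$ are isomorphic.
\end{proposition}

\begin{proof}
Take $Y_i\in\SL_2(\Hc)$ with $Y_i(0)=1$. Put $L=L_1$ and $N=\left(\begin{smallmatrix}1&L\\0&1\end{smallmatrix}\right)$. By Lemma~\ref{lem:frame} and the hypothesis,
\begin{equation}\label{eq:T}
T_1,T_2\in\GL_2(\Sc^b)\,N\,\GL_2(\Ec).
\end{equation}
Apply Lemma~\ref{lem:growth} to $L$, and put $\rho=\rho_n$ and $S=|L|_\rho$ with $n$ large. The constants implied by $\gg$ and $\ll$ below do not depend on $n$.

\emph{Step 1: a large lattice of constant matrices.} Let $\Lambda$ be the lattice of all $X\in\Mat_2(\Ec)$ with $|T_2XT_1^{-1}|_\rho\le1$. We have
\[
N\begin{pmatrix}a&b\\c&d\end{pmatrix}N^{-1}=\begin{pmatrix}a+cL&b+(d-a)L-cL^2\\c&d-cL\end{pmatrix},
\]
and this has norm at most $1$ if $|a|,|b|\le1$, $|d-a|\le S^{-1}$ and $|c|\le S^{-2}$. So the $4\times4$ determinant of a basis of $\Lambda$ has absolute value $\gg S^{-3}$.

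By Lemma~\ref{lem:lattice} we may take a basis of $\Lambda$ that is also a basis of $\Mat_2(\Ec^+)$. Its determinant is a unit of $\Ec^+$, so it keeps its absolute value at $x=0$. Setting $x=0$ gives $A_1,\dots,A_4\in\Mat_2(K)$ with
\begin{equation}\label{eq:volume}
|A_1\wedge\dots\wedge A_4|\gg S^{-3},\qquad|Y_2A_lY_1^{-1}|_\rho\le1 .
\end{equation}

\emph{Step 2: three points far apart.} By \eqref{eq:T}, some entry of $T_i$ has the form $s_1L+s_0$ with $s_0,s_1\in\Sc^b$ and $s_1\ne0$. Let $ty^k$ be its largest term at radius $\rho$. Lemma~\ref{lem:growth} shows that $k$ and $\ord t$ are $\ll p^{hn}$. As $t\in\Ec^+$, we get
\[
|t|_\rho\,\rho^k\ge|t|\,\rho^{k}\rho^{\ord t}\gg S .
\]
So the supremum $S_i$ of $|Y_i(x')Y_i(x)^{-1}|$ over $|x|,|x'|\le\rho$ satisfies $S_i\gg S$. Finitely many functions on a closed polydisc attain their sup norms simultaneously. We can therefore choose $x_0,x_1,x_2\in\CC_p$ of absolute value at most $\rho$ with $|Y_i(x_j)Y_i(x_l)^{-1}|=S_i$ for $i=1,2$ and all $j\ne l$.

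\emph{Step 3: conclusion.} For fixed $i$, consider the three norms $\|v\|_{i,j}=|Y_i(x_j)v|$ on $\CC_p^2$. In the tree of $\SL_2(\CC_p)$ they have mutual distances $2\log S_i$, so they are the tips of a tripod with legs of length $\log S_i$. The group $\SL_2(\CC_p)$ is transitive on triples of ends. After a change of basis of determinant $1$, depending on $i$, we therefore have
\[
\|v\|_{i,j}=\max\bigl(S_i^{1/2}|\la\xi_j,v\ra|,\ S_i^{-1/2}|v|\bigr),\qquad\xi_0=(1,0),\ \xi_1=(0,1),\ \xi_2=(1,1).
\]
Each $A=A_l$ satisfies $\|A\xi_j\|_{2,j}\le\|\xi_j\|_{1,j}$, so $|\la\xi_j,A\xi_j\ra|\ll S^{-1}$. If $A=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ in the new bases, this says that $|b|,|c|,|a-d|\ll S^{-1}$. By \eqref{eq:volume}, one of the four matrices has $|a|\gg1$, and hence $|\det A|\gg1$.

These matrices lie in $\Mat_2(\Oc_K)$, because $Y_i(0)=1$. Let $A$ now be a limit point of them as $n\to\infty$. Then $A$ is invertible and $Y_2AY_1^{-1}$ is bounded, so $M_2A=M_1$.
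\end{proof}

\subsection{Uniqueness of the quasi-logarithm}
Let $\phi\in xR$ have separable reduction. It acts on $\Ec$ and $\Sc$ by $x\mapsto\phi(x)$ and $y\mapsto\phi(x+y)-\phi(x)$. The last series is an invertible change of the coordinate $y$ over $\Oc_\Ec$. So $\phi^*$ takes systems of type $\Fc$ to systems of type $\phi^*\Fc$, and it preserves irreducibility. If $[\phi^*L_1]$ and $[\phi^*L_2]$ are proportional, then so are $[L_1]$ and $[L_2]$, since the factor is a limit of quotients of coefficients.

\begin{lemma}\label{lem:sqrt}
Let $e_1,e_2\in1+y\ps{\Oc_\Ec}{y}$ satisfy $e_1^2\sim e_2^2$. Then $\phi^*e_1\sim\phi^*e_2$ for some $\phi\in xR$ with separable reduction.
\end{lemma}

\begin{proof}
Write $(e_1/e_2)^2=g(x+y)/g(x)$ with $g\in\Oc_\Ec^\times$. We may multiply $g$ by constants, and by squares if we change $e_1$ within its class. We claim that we can make $\Ec(\sqrt g)/\Ec$ unramified. This is automatic for odd $p$.

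Let $p=2$. A square in $\ps{\ls{\Bbbk}{x}}{y}$ has no linear term, so $\red g\,'=0$ and $\red g$ is a square. We may thus assume $g=1+\pi^jg_1$ with $j\ge1$ and $g_1\in\Oc_\Ec$. Suppose that $|\pi^j|>|4|$. If $\red g_1$ is constant, dividing by a constant increases $j$. Otherwise write $e_1/e_2=1+s$. Then $|2s+s^2|=|\pi^j|$ forces $|s|^2=|\pi^j|$. So $j$ is even and $\red g_1(x+y)-\red g_1(x)$ is a square. Hence $\red g_1=\red g_2^{\,2}$ for some $g_2$, and dividing by $(1+\pi^{j/2}g_2)^2$ increases $j$. We reach $g\equiv1\pmod4$, which proves the claim.

If $\Ec(\sqrt g)$ is a constant extension, then $g$ is a constant times a square, and $\phi=x$ works. Otherwise the residue extension is separable and totally ramified. It is then given by some $\red\phi\in x\ps{\Bbbk}{x}$, and $g\circ\phi$ is a square for any lift $\phi$.
\end{proof}

\begin{proposition}\label{prop:unique}
Let $M_1,M_2$ be systems of type $\Fc$ with $e_1^2\sim e_2^2$. If $M_1$ is irreducible, then $M_1$ and $M_2$ are isomorphic.
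\end{proposition}

\begin{proof}
By Proposition~\ref{prop:ff} it is enough to show that $\Ec[L_1]=\Ec[L_2]$. For this we may pull back by series with separable reduction. We shall replace the $M_i$ by limits that have the same lines $\Ec[L_i]$ and whose Riccati equations \eqref{eq:riccati} have a common solution.

\emph{Step 1: Frobenius on the rank one part.} By Lemma~\ref{lem:sqrt} we may assume $e_1\sim e_2$. Let $\varphi$ be a $K$-linear twist of degree $Q>1$. Lemma~\ref{lem:count} gives $\varphi^j(e_1^2)/\varphi^i(e_1^2)=g(x+y)/g(x)$ for some $i<j$ and some $g$. Putting $y=(\zeta-1)x$ with $\zeta^{Q^i}=1$ shows that $g\in\varphi^i(\Ec)$. So, after replacing $\varphi$ by a power, $\varphi(e_1)^2\sim e_1^2$.

Apply Lemma~\ref{lem:sqrt} again. Since $\phi^*\varphi^*M_1=\varphi^*\phi^*M_1$, we may assume $\varphi(e_1)\sim e_1$. Replace $\varphi$ by $\varphi^h$, so that $\epsilon=Q^{1/h}$ is an integral power of $p$. Choose frames $(\bp_i,\bn_i)$ with $e_1=e_2=e$. For some $g\in\Oc_\Ec^\times$ we then have
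\begin{equation}\label{eq:gn}
\varphi^n(e)=e\,\frac{g_n(x+y)}{g_n(x)},\qquad g_n=g\,\varphi(g)\cdots\varphi^{n-1}(g).
\end{equation}

The space $\Qc_0=\{s\in\Qc:\partial_1s=2\beta s\}$ contains $[L_1]$ and $[L_2]$. It has finite dimension over $K$, since its $K$-independent elements are $\Ec$-independent. It is stable under $\mathsf As=g^{-2}\varphi(s)$, and $\epsilon\mathsf A^{-1}$ is an isometry of it by \eqref{eq:slope}. The isometry group is compact. We restrict $n$ to a sequence tending to infinity along which $(\epsilon\mathsf A^{-1})^n\to1$.

Choose a linear section $s\mapsto\hat s$ from $\Qc_0$ to $\Sc$. There is a constant $C$ with $|g^{-2}\varphi(\hat s)-\widehat{\mathsf As}|\le C\|s\|$. Iterating gives $|g_n^{-2}\varphi^n(\hat s)-\widehat{\mathsf A^ns}|\le C\|s\|$. So $s_{i,n}=(\epsilon\mathsf A^{-1})^n[L_i]$ satisfies
\begin{equation}\label{eq:ante}
\epsilon^ng_n^2L_i=\varphi^n(\hat s_{i,n})+O(1),\qquad s_{i,n}\to[L_i].
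\end{equation}
Here $O(1)$ denotes an element of $\Sc^b$ whose norm is bounded independently of $n$.

\emph{Step 2: choice of vectors.} Let $\psi(\sum c_jx^j)=\sum c_{jQ}x^j$, acting on $\Hc$ and on $\Ec$. Choose $v_i\in M_i$ whose $\bp_i$-coordinate $t_i$ lies in $\Oc_\Ec^\times$. For a fixed large $N$ we can find $a_{1,n}\in x^{Q^n}R$ with $a_{1,n}t_1/g_n\equiv x^{NQ^n}\pmod\pi$. The distance from $x^{Q^n}t_1/t_2$ to $R$ tends to $0$, so there are $a_{2,n}\in R$ with $|a_{2,n}t_2-a_{1,n}t_1|\to0$. Put
\[
m_{i,n}=\psi^n(a_{i,n}v_i)\in\Hc^2,\qquad f_{i,n}=\psi^n(a_{i,n}t_i/g_n)\in\Oc_\Ec .
\]
Then $f_{1,n}$ is obtained from $a_{1,n}t_1$ by applying $f\mapsto\psi(f/g)$ a total of $n$ times. If $x^{-l}R+\pi^j\Oc_\Ec$ contains $t_1$ and $1/g$, with $l\ge0$, then it is stable under this map. So the $f_{1,n}$ form a weakly relatively compact set. Along a subsequence, $f_{1,n}$ and $f_{2,n}$ tend weakly to the \emph{same} limit $f$, and $f\equiv x^N\pmod\pi$.

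\emph{Step 3: an estimate.} The vector $\varphi^n(m_{i,n})$ is the average of the Taylor series of $a_{i,n}v_i$ over $y=(\zeta-1)x$ with $\zeta^{Q^n}=1$. In particular it lies in $M_i$. By \eqref{eq:gn}, its $\bp_i$-coordinate is $g_n\varphi^n(f_{i,n})$.

The average of $(\zeta-1)^k$ is an integer divisible by $p^{\lfloor k/Q^n\rfloor}$, because $(X-1)^{Q^n}\equiv X^{Q^n}-1\pmod p$. The coefficients of $L_i$ are $O(k^{1/h})$. So the $\bn_i$-coordinate has absolute value $O(Q^{n/h})$, and is bounded after multiplication by $\epsilon^n$. Now \eqref{eq:change} and \eqref{eq:gn} give
\[
\epsilon^n\kappa_{\varphi^n(m_{i,n})}=\varphi^n\bigl(f_{i,n}(x)f_{i,n}(x+y)e\bigr)\,\epsilon^ng_n^2L_i+O(1).
\]
The Wronskian of $m_{i,n}$ is bounded, and nonzero for large $n$, since this holds for $\varphi^n(m_{i,n})$. By Lemma~\ref{lem:system}, $\kappa_{i,n}=\epsilon^n\kappa_{m_{i,n}}$ lies in $\Sc$ and has coefficients in $\Ec^+$. From \eqref{eq:ante} and \eqref{eq:slope} we obtain
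\begin{equation}\label{eq:key}
\kappa_{i,n}=f_{i,n}(x)f_{i,n}(x+y)\,e\,\hat s_{i,n}+O(1).
\end{equation}
The frame of $M(m_{i,n})$ with $\bp=m_{i,n}$ has invariant $e\,f_{i,n}(x+y)/f_{i,n}(x)$, as one sees after applying $\varphi^n$. So \eqref{eq:diff} and \eqref{eq:key} give
\begin{equation}\label{eq:key2}
\partial_1\kappa_{i,n}=(\beta+f_{i,n}'/f_{i,n})\,\kappa_{i,n}+O(1).
\end{equation}

\emph{Step 4: the limit.} By \eqref{eq:key}, the $k$-th coefficient of $\kappa_{i,n}$ is $O(k)$, uniformly in $n$. Pass to a subsequence along which all coefficients converge weakly. The limit $\kappa_i\in\ps{\Ec^+}{y}$ satisfies
\[
\kappa_i\approx f(x)f(x+y)\,e\,L_i,\qquad\partial_1\kappa_i\approx\beta_f\kappa_i,\qquad\text{where }\beta_f=\beta+f'/f .
\]

View these series as functions of $(x_1,x_2)=(x,x+y)$. The convergence is uniform on closed bidiscs. So $\kappa_i$ inherits the Pl\"ucker relation
\[
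\kappa_i(a,b)\kappa_i(x_1,x_2)=\kappa_i(a,x_1)\kappa_i(b,x_2)-\kappa_i(b,x_1)\kappa_i(a,x_2).
\]
Taking $a,b\in\pi\Oc_K$ with $\kappa_i(a,b)\ne0$, we get $\kappa_i=\kappa_{n_i}$ for some $n_i\in\Hc^2$. Its Wronskian $w_i$ is nonzero and bounded. Comparison with \eqref{eq:diff} shows that the frame of $M(n_i)$ with $\bp=n_i$ has invariants $\beta_f$ and $e_f=e\,f(x+y)/f(x)$. Its series $L$ is therefore
\begin{equation}\label{eq:final}
\int_0^yw_i(x+t)\,e_f(t)^{-2}\,dt=\kappa_i/e_f\approx f^2L_i .
\end{equation}

By Proposition~\ref{prop:ff}, $M(n_1)$ is isomorphic to $M_1$, so it is irreducible. Hence $\beta_f\notin\Frac R$, because $n_1'-\beta_fn_1$ spans a $\partial$-stable line. On the other hand, \eqref{eq:riccati} for $n_1$ and $n_2$ gives
\[
\Bigl(\frac{w_1'}{w_1}-\frac{w_2'}{w_2}\Bigr)\beta_f=\frac{\la n_1',n_1''\ra}{w_1}-\frac{\la n_2',n_2''\ra}{w_2}\in\Frac R .
\]
So $w_1/w_2$ is constant, and \eqref{eq:final} shows that $[L_1]$ and $[L_2]$ are proportional.
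\end{proof}

\subsection{The proof}\label{ss:proof}
Assume that the system $M$ of $\Phi$ is irreducible. We prove case (ii) of Theorem~A. We may suppose that $K/\QQ_p$ is Galois. Replacing $m$ by $mA$ changes $\Phi$ by a M\"obius transformation, and we do so freely.

\emph{Step 1: the field $F$.} Let $\mathfrak W$ be the group of continuous automorphisms of $\breve K$ that induce an integral power of Frobenius on $\overline\FF_p$. It is a quotient of the Weil group of $\QQ_p$, and its elements of nonnegative degree define twists. By Lemma~\ref{lem:count} and Proposition~\ref{prop:unique}, the systems $\tau^*M$ fall into at most $h$ isomorphism classes.

A matrix is bounded if and only if its twist is, so each twist permutes these classes. Thus $\mathfrak W$ acts on them. The stabilizer of the class of $M$ is the image of the Weil group of a field $F\subset\breve K$ with
\begin{equation}\label{eq:degF}
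[F:\QQ_p]\le h .
\end{equation}

Extend scalars to $\breve K$. For twists $\tau$ in the stabilizer write $\tau^*M=MA_\tau$. By \eqref{eq:schur}, the $A_\tau$ form a cocycle with values in $\PGL_2(\breve K)$. The Brauer group of $\breve F$ vanishes, so this cocycle is a coboundary on $\Gal(\breve K/\breve F)$. After a M\"obius transformation, $M$ therefore descends to a system $M_0$ over $\breve F$. Moreover $\varphi^*M_0=M_0A$ for some $A\in\GL_2(\breve F)$, where $\varphi$ is now the twist of degree $q$ given by $\sigma$. Put $\bF(n)=\varphi(n)A^{-1}$.

\emph{Step 2: the slopes.} The map $\bF$ preserves $U$. In a frame of $M_0$ we can thus write $\bF\bn=\alpha\bn$ and $\bF\bp=\delta\bp+c\bn$. Comparing Taylor series gives $\alpha\varphi(L)\approx\delta L$. By \eqref{eq:slope},
\[
|\delta/\alpha|=q^{-1/h}=|\varpi|^{[F:\QQ_p]/h}.
\]
Since $M_0$ is defined over $\breve F$, the last exponent is an integer. So $[F:\QQ_p]=h$ by \eqref{eq:degF}. Scale $A$ so that $|\alpha|=1$ and $|\delta|=|\varpi|$.

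\emph{Step 3: a $p$-divisible group.} For large $j$, the lattice spanned by $\bp$ and $\varpi^{-j}\bn$ is stable under $\partial$ and $\bF$, and the cokernel of the linearization of $\bF$ has length one. Its intersection $\MM$ with $M_0$ is free over $\ps{\Oc_{\breve F}}{x}$ by Lemma~\ref{lem:lattice}. It is stable under $\partial$ and $\bF$, and the cokernel of $\varphi^*\MM\to\MM$ is killed by $\varpi$. The connection is topologically nilpotent, since $\partial^k=k!\,\partial^{[k]}$.

Let $\sigma_0$ be the Frobenius $x\mapsto x^p$ of $\ps{W(\overline\FF_p)}{x}$, and write $q=p^f$. Consider $\bigoplus_{i=0}^{f-1}\sigma_0^{i*}\MM$, with the Frobenius given by $\bF$ on $\sigma_0^{f*}\MM=\varphi^*\MM$ and by the identity on the other summands. This is a Dieudonn\'e crystal with an action of $\Oc_F$. By de Jong \cite[Main Theorem~1]{dJ95}, the Dieudonn\'e functor over $\operatorname{Spf}\ps{\overline\FF_p}{x}$ is an equivalence. So the crystal comes from a $p$-divisible group $H$ of dimension one and height $2[F:\QQ_p]$, with an action of $\Oc_F$.

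The action on the Lie algebra is through an embedding of $\FF_q$ in $\overline\FF_p$. Replacing $H$ by a Frobenius pullback, which is isogenous to it, we may assume that this is the given embedding. The closed fibre of $H$ is connected, since otherwise the connected--\'etale sequence would make $M_0$ reducible. So $H$ is a deformation of the formal $\Oc_F$-module of height two. Let $z_0\in x\ps{W(\overline\FF_p)}{x}$ lift its classifying map. After a M\"obius transformation,
\begin{equation}\label{eq:pull}
M=z_0^*M_F .
\end{equation}
We have $\red z_0\ne0$ because $M$ is unbounded.

\emph{Step 4: the map $z$.} We have identified the systems, and it remains to match $m$ with a Hodge line. Put $m_0=m_F\circ z_0$ and $\bn_0=\bn_F\circ z_0$. Since $w(m)\ne0$, the vector $m$ is proportional to $m_0+c\bn_0$ for some $c\in\Ec$.

Let $z_n=\phi_F^{\circ n}\circ z_0$. Let $L_F^{z_n}$ be the series $L$ of the frame $(m_F,\bn_F)$, with $z_n$ substituted in its coefficients. By (LT3), for $t\in\pi\Oc_\Ec$ the vector $(m_F\circ(z_n+t))\Pi^{-n}$ is proportional to
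\[
m_0+c_nL_F^{z_n}(t)\,\bn_0,\qquad\text{where }|c_n|=|\varpi|^{-n}.
\]
The derivative of $L_F^{z_n}$ is a unit of $\ps{\Oc_\Ec}{y}$, so $L_F^{z_n}$ maps $p^2\Oc_\Ec$ onto itself. For large $n$ we can therefore solve $c_nL_F^{z_n}(t)=c$. Put $z=z_n+t$. Replace $m$ by $m\Pi^n$ and $z_0$ by $z_0^{q^n}$. Then \eqref{eq:pull} still holds, $z\equiv z_0\pmod\pi$, and $m$ is proportional to $m_F\circ z$.

Thus $z-z_0$ is a simple root of $\Xi(t)=\la m,m_F\circ(z_0+t)\ra$, a series with coefficients in $\Ec^+$ of size $O(k)$. Take a Laurent polynomial $t_1$ very close to this root, and work in the Banach algebra of bounded functions on $r\le|x|<1$. As $r\to1$, the norms of $t_1$, $\Xi(t_1)$ and $1/\Xi'(t_1)$ in this algebra tend to their Gauss norms. So Newton's iteration starting from $t_1$ converges in it for $r$ near $1$.

Hence $z$ is analytic on such an annulus, and $\Phi=\Phi_F\circ z$ there. For $r$ near $1$ we have $|z(x)|=|x|^{\ord z}$, so $z$ is a finite map onto an annulus. It is \'etale because $\Phi$ is.

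\emph{Step 5: equivariance.} Let $\gamma\in\Aut(\Phi)$, and let $d$ be a matrix such that $m\circ\gamma$ is proportional to $md$. Then $Md=\gamma^*M=z_1^*M_F$, where $z_1\in x\ps{W(\overline\FF_p)}{x}$ lifts $\red z_0\circ\red\gamma$. So $M$ and $Md$ are both defined over $\breve F$, and by (LT2) the twist $\varphi^*$ multiplies both by $\Pi$. By \eqref{eq:schur} we can scale $d$ to lie in $\GL_2(\breve F)$, and then $\Pi\sigma(d)=c\,d\Pi$ for a scalar $c$. Taking determinants gives $|c|=1$. Every unit of $\breve F$ has the form $b/\sigma(b)$, so we can rescale to get $d\in D^\times$.

If $\gamma$ is close to the identity, then $d$ can be taken close to $1$. The maps $z\circ\gamma$ and $\gamma_d\circ z$ have the same composite with $\Phi_F$. Near a fixed point of the annulus, both take values in a disc on which $\Phi_F$ is injective. So they are equal. This proves (ii).\qed

\subsection{The unramified case}
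Let $K/\QQ_p$ be unramified. In \S\ref{ss:proof} we then have $\breve F=\breve K$ and $q=p^h$, and we may take $\varpi=p$. By (LT2) we may assume in \eqref{eq:pull} that $\red z_0$ is not a $q$-th power.

Let $e_0,L_0$ be the invariants of the frame $(m_0,\bn_0)$. Then $L_0=L_F^{z_0}\circ\nu$, where $\nu=z_0(x+y)-z_0(x)$. Write $m=f\cdot(m_0+c\bn_0)$. By \eqref{eq:change},
\begin{equation}\label{eq:Delta}
L=f^2(L_0+\Delta),\qquad\Delta=c(x+y)e_0^{-2}-c(x).
\end{equation}
By Proposition~\ref{prop:formal} applied to $\Phi_F$, the series $L_F^{z_0}$ is a unit times the logarithm of a formal group $\Fc_0$. Comparing growth in \eqref{eq:Delta} shows that $\Fc_0$ has height $h$.

\emph{The map $\red z_0$ is separable.} Since $p$ is a uniformizer of $\Ec$, the Newton polygons of $L$ and $L_F^{z_0}$ have their vertices exactly at the powers of $q$. By \eqref{eq:Delta}, the Weierstrass degree of $\nu$ is a power of $q$. This degree is the inseparable degree of $\red z_0$, so it is $1$.

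\emph{We have $|\Delta|<1$.} Let $\Theta$ be the difference in $\Fc_0$ between $\nu(\Fc(y_1,y_2))$ and $\Fc_0(\nu(y_1),\nu(y_2))$. By \eqref{eq:Delta},
\[
L_F^{z_0}(\Theta)=\Delta(y_1)+\Delta(y_2)-\Delta(\Fc(y_1,y_2)).
\]
The right side is bounded and $L_F^{z_0}$ is not, so $\Theta\equiv0\pmod p$. Both sides are then divisible by $p$. If $|\Delta|\ge1$, a multiple of $\Delta$ would reduce to a nonzero homomorphism from $\red\Fc$ to the additive group. This is impossible in finite height.

The linear term of \eqref{eq:Delta} now gives $2\ord f+\ord z_0'=\ord w(m)=0$. In particular $\ord f\le0$.

\emph{We have $|c|<1$.} Otherwise $c(x+y)/c(x)\equiv e_0^2\pmod p$. By (LT3), $\alpha_0=\alpha_F\circ z_0$ satisfies $\alpha_0(x+y)/\alpha_0(x)\equiv e_0^{1-q}\pmod p$. So $c^{q-1}\alpha_0^2$, scaled to be a unit, has constant reduction, and $\ord c<0$. But $fc=\la m_0,m\ra$ lies in $\Ec^+$, so $\ord f+\ord c\ge0$. This is a contradiction.

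It follows that $m=a_0\,(m_F\circ z_0)+b_0\,(m_F'\circ z_0)$ with $a_0,b_0\in\Ec^+$, $|b_0|<|a_0|$ and $\ord a_0=\ord f$. Hence $\ord f=\ord z_0'=0$ and $b_0/a_0\in pR$.

Write $m_F\circ(z_0+t)=a(t)\,(m_F\circ z_0)+b(t)\,(m_F'\circ z_0)$, so that $|a_k|,|b_k|\le k$ for $k\ge1$. This vector is proportional to $m$ at $t=ps$ exactly when
\[
p^{-1}\bigl(b(ps)-(b_0/a_0)\,a(ps)\bigr)=0 .
\]
The left side is a series in $s$ over $R$ whose coefficients tend to $0$. By (LT1), it is congruent modulo $(p,x)$ to $s$ plus a constant. Hensel's lemma gives a root $s\in R$. Then $z=z_0+ps$ is an automorphism of $\DD$, and $\Phi=\Phi_F\circ z$.

Finally, use $z$ to identify $\Phi$ with $\Phi_F$, and let $\gamma\in\Aut(\Phi)$. By Step~5, $m_F\circ\gamma=J\,m_Fd$ with $d\in D^\times$ and $J\in(\Ec^+)^\times$. Taking Wronskians gives $|J|^2|\det d|=1$, so $d$ can be scaled into $\Oc_D^\times$. Both $\gamma$ and $\gamma_d$ preserve the disc $|x|\le|p|$, so they are equal by (LT1). This completes the proof of Theorem~A.\qed

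\section{Applications}\label{s:app}

\subsection{$p$-adic Lie groups}

\begin{proof}[Proof of Theorem~B]
The group $G$ acts continuously, for the operator norm, on the functions on each large closed disc in $\DD$. These actions are therefore analytic, and they embed the Lie algebra of $G$ in $\Hc\partial$. Let $\mathfrak L$ be the $K$-span of the image.

A point has finite orbit exactly when it is a common zero of $\mathfrak L$. If there is such a point, then filtering by the order of vanishing shows that $\mathfrak L$ is solvable. So in both parts of the theorem $\mathfrak L$ has no common zero.

The reduction of $G$ is an infinite compact $p$-adic Lie group. So some $u\in G$ has reduction of infinite order. By Weierstrass preparation $u$ has a fixed point, and hence a nonzero element of $\mathfrak L$ has a zero. Therefore $\dim\mathfrak L\ge2$.

By Lie's classification of transitive algebras of formal vector fields in one variable, there is a coordinate $\Phi\in x+x^2\ps{K}{x}$ such that $\mathfrak L$ has basis $\partial_\Phi,\Phi\partial_\Phi$ or $\partial_\Phi,\Phi\partial_\Phi,\Phi^2\partial_\Phi$. Being a quotient of two elements of $\mathfrak L$, the series $\Phi$ is meromorphic on $\DD$. At a point of local degree $n$, a vector field vanishing to order $j$ on $\PP^1$ pulls back to one of order $nj-n+1$. This is $0$ only if $n=1$ and $j=0$. So $\Phi$ is \'etale, and it has no poles if $\dim\mathfrak L=2$.

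Each $\gamma\in G$ normalizes $\mathfrak L$, so $\Phi\circ\gamma$ is a rational function of $\Phi$. The same holds for $\gamma^{-1}$, so this function has degree one. Thus $G\subset\Aut(\Phi)$.

In case (i) of Theorem~A, each $\theta(\gamma)$ fixes the one value omitted by the logarithm. So $\theta(\gamma)$ is affine and $\gamma(x)-_\Gc\gamma(0)$ is an automorphism of $\Gc$. This case holds if $\dim\mathfrak L=2$, by Proposition~\ref{prop:red}, and it is impossible if $\dim\mathfrak L=3$.
\end{proof}

\subsection{Multipliers}

\begin{proof}[Proof of Theorem~C]
Let $\ell=\lim_j(u^{\circ j!}(x)-x)/(j!\log\lambda)\in\Hc$ be Lubin's Lie logarithm \cite[\S4]{Lub}, normalized so that $\ell'(0)=1$. It satisfies $\ell\circ u=u'\ell$, and its zeros are the periodic points of $u$. At a point of period $n$ and multiplier $\mu$, its derivative is $\log\mu/(n\log\lambda)$. By hypothesis this is $\pm1$.

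The fixed points of the iterates of $u$ are therefore simple, and their number is unbounded because $\red u^{\circ j!}\to x$. So $|\ell|_r\to\infty$. Put
\[
P=(\ell'^2-2\ell\ell''-1)/\ell^2 .
\]
The numerator and its derivative $-2\ell\ell'''$ vanish at the zeros of $\ell$, so $P\in\Hc$. By \eqref{eq:logder}, $P\in\Ec^+$. A direct computation shows that, whenever $\ell E'=E$, the functions $\ell$, $\ell E$ and $\ell/E$ are solutions of
\begin{equation}\label{eq:ode}
v'''+Pv'+\tfrac12P'v=0 .
\end{equation}

We apply this at the point $x+y$. Put
\[
E=\exp\int_0^y\frac{dt}{\ell(x+t)},\qquad v=\frac{\ell(x+y)}{\ell(x)},\qquad s=\ell(x)(E-1).
\]
Then $v$, $vs$ and $vs^2/E$ are solutions with leading terms $1$, $y$ and $y^2$. Fix $\rho<1$. By \eqref{eq:logder} and the unboundedness of $\ell$, their $k$-th coefficients satisfy $|\cdot|_r\le C_\rho\rho^{-k}$ for all $r$ near $1$. The same then holds for the solutions of the form $y^i+O(y^3)$, $i=0,1,2$, whose coefficients lie in $\Ec^+$. Setting $x=0$ shows that all formal solutions of \eqref{eq:ode} converge on $\DD$.

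Let $\Phi\in x+x^2\ps{K}{x}$ be the solution of $\ell\Phi'=\Phi$. Then $\Phi\circ u=\lambda\Phi$, and $\ell\Phi\in\Hc$ by what we have shown. So $\Phi$ is meromorphic. Since $\Phi'/\Phi=1/\ell$, it is \'etale, with a zero where $\ell=0$, $\ell'=1$ and a pole where $\ell=0$, $\ell'=-1$.

If there are no poles, Proposition~\ref{prop:red} applies. Otherwise $\Phi$ attains both fixed points of $\theta(u)$. This excludes case (i) of Theorem~A, so case (ii) holds.
\end{proof}

\subsection{Commuting power series}
The following consequence uses only Section~\ref{s:formal}.

\begin{corollary}\label{cor:lubin}
Let $g\in x\ps{\Oc_K}{x}$ be noninvertible and of finite Weierstrass degree, and suppose that all roots of its iterates are simple. If $g$ commutes with a nontorsion invertible series $u\in x\ps{\Oc_K}{x}$, then $g$ and $u$ are endomorphisms of a formal group over $\Oc_K$.
\end{corollary}

\begin{proof}
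The limit $\Phi=\lim g^{\circ n}/g'(0)^n$ lies in $\Hc$ and linearizes both $g$ and $u$ \cite[\S\S1--2]{Lub}. Its derivative lies in $1+xR$ \cite[Lemma~2.2]{Be19}, and $\red u$ has infinite order \cite[Corollary~4.3.1]{Lub}. Now apply Proposition~\ref{prop:red}.
\end{proof}

Suppose in addition that $g$ has height $[K:\QQ_p]$ in the sense of \cite{HL}, and that every unit is the linear coefficient of a series commuting with $g$. Then the formal group has that height and admits multiplication by $\Oc_K$, so it is a Lubin--Tate group. This is the final conjecture of \cite{HL}, under the standing assumption of simple roots made there.

\subsection{Final remarks}
The last assertion of Theorem~A fails over some ramified fields.

\begin{example}\label{ex}
Let $F=\QQ_2$. The explicit series $\phi_0,\phi_1$ of \cite[\S25]{GH} show that $\Psi(Z)=2^{1/3}(\phi_0/\phi_1)(2^{1/3}Z)$ has reduction $Z^2+1/Z$ on the closed unit disc. Take $\omega,c\in\FF_{16}$ with $\omega^2+\omega=c^4+c=1$, and put
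\[
g=x^3+\omega x^2+\omega x+c,\qquad V=g^2+\frac1{x^2+x}.
\]
The map $V$ from the affine line to $\PP^1$ is \'etale. One checks that
\[
Z=g+x^{-1}+\omega x^{-2}+(c^2+1)x^{-3}+(\omega^2+\omega c^2)x^{-4}+c^2x^{-5}
\]
satisfies $Z^2+1/Z\equiv V\pmod{x^{-12}}$. By Hensel's lemma, $Z$ can be corrected by $O(x^{-6})$ to an exact solution over a finite field.

Lift $V$ to a rational function $\hat V$ of the same degree. Newton's method, as in Step~4 of \S\ref{ss:proof}, gives $\Psi(\hat Z)=\hat V$ on a thin annulus $1<|x|<1+\varepsilon$. On this annulus $x_1=\hat Z^{1/3}$ is a coordinate. Use it to glue the disc $|x|<1+\varepsilon$ to the annulus $1<|x_1|<2^{1/9}$. The result is the complement of a closed disc in a curve of genus zero, so it is an open unit disc over a finite extension of $\QQ_2$.

The maps $\hat V$ and $\Psi(x_1^3)$ glue to an \'etale map $\Phi$ on this disc. For $d$ near $1$, the automorphism $\gamma_d$ lifts to the annulus by extracting a cube root, and to the inner disc by the implicit function theorem. So $\Phi$ satisfies Theorem~A(ii), with $z$ of degree $3$.

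The formal group $\Fc$ of $\Phi$ has height one, and the differential $\red\eta\,dx$ does not depend on the coordinate. It is the pullback by $\red z$ of the corresponding differential for $\Phi_{\QQ_2}$. So the positive integer $\ord\eta+1$ is three times as large for $\Phi$ as for $\Phi_{\QQ_2}$. Since $\Phi_{F}$ gives height $[F:\QQ_p]$, the map $\Phi$ is not a period map in any coordinate.
\end{example}

Our results do not classify the Lie groups with a finite orbit, all of which have solvable Lie algebra. Nor do they treat commuting series with multiple roots. In those situations $\Phi$ may have infinitely many critical points, or may not extend to the disc. The following question seems to us the natural next step.

\begin{question}
Let $K$ be unramified. Let a compact $p$-adic Lie group act on $\ps{\Oc_K}{x_1,\dots,x_{n-1}}$, faithfully modulo $p$, with vector fields spanning a form of $\mathfrak{sl}_n$ over $K$. Is the action conjugate over $\breve K$ to that of a subgroup of a Morava stabilizer group on a Lubin--Tate space of height $n$?
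\end{question}

Theorem~B gives a positive answer for $n=2$.

\end{document}
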